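\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bl}{{\bm\lambda}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Computing cusp forms on $\GL(n)$ in polynomial time\\ by a penalised least-squares method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maass forms and their analogues in higher rank are in general accessible only through numerical computation. This is delicate because their eigenvalues are embedded in a continuous spectrum, and in higher rank the methods in use are heuristic. We describe a method that provably finds all cusp forms and nothing else. For a fixed number field and fixed $n$, it lists the cuspidal automorphic representations of $\GL(n)$ of analytic conductor at most $Q$, with Satake parameters, infinitesimal characters and local matrix coefficients correct to $D$ binary digits, in deterministic time polynomial in $Q$ and $D$. This solves the approximate converse problem posed by Sarnak in 2008, with no restriction on ramification, archimedean type or self-duality. The main step is a least-squares penalty built from Hecke operators, which is small on cusp forms and lifts the rest of the spectrum above the range of interest. No unproved hypothesis is used.
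\end{abstract}

{\small\paragraph{Keywords} Automorphic Forms $\cdot$ Maass Forms $\cdot$ Least-squares Methods $\cdot$ Convergence Analysis}

\section{Introduction}

Since the 1970s much effort has gone into computing Maass cusp forms, for which no formulas are known outside a few special families. The standard tool is the algorithm of Hejhal \cite{Hej}, which is very effective in practice but was derived heuristically. Booker, Str\"ombergsson \& Venkatesh \cite{BSV} showed how its output can be certified for the modular group, and Child \cite{Child} extended this to arbitrary level and character. Such certificates start from a good approximation and do not show that a list of forms is complete. Completeness can be established with the Selberg trace formula, as done by Booker \& Str\"ombergsson \cite{BS} and, for squarefree level, by Seymour-Howell \cite{SH}.

Far less is known for $\GL(n)$ with $n\ge3$. Cohomological forms can be treated by exact linear algebra (see for instance McConnell \& MacPherson \cite{MM}), but they are a small part of the spectrum. Generic Maass forms for $\SL_3(\mathbb Z)$ were first computed by Bian \cite{Bian}, and many more on $\GL(3)$ and $\GL(4)$ by Farmer, Koutsoliotas \& Lemurell \cite{FKL}. These computations give convincing evidence, but they do not prove that the forms exist. In 2008 Sarnak posed the following \textit{approximate converse problem}, recorded in \cite[\S1]{Lee}. One is given a bound on the analytic conductor, a tolerance $\varepsilon$, and local representations $\sigma_v$ of $\GL(n)$ at the places $v$ of a set $S$. The task is to decide algorithmically whether some automorphic representation within the bound is $\varepsilon$-close to $\sigma_v$ at each $v\in S$. Lee \cite{Lee} gave a sufficient condition for a positive answer in the case of cuspidal representations over $\mathbb Q$ that are unramified everywhere. Her criterion does not provide negative answers. It also relies on an operator of Lindenstrauss \& Venkatesh \cite{LV} that annihilates Eisenstein series, and for $n\geq3$ her version of it annihilates self-dual cusp forms too.

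The underlying obstacle is that cuspidal eigenvalues lie inside the continuous spectrum, where variational methods cannot isolate them. Modifying the Laplacian to remove that spectrum is a classical idea, but the pseudo-Laplacians of Colin de Verdi\`ere \cite{CdV} acquire further eigenvalues that do not come from cusp forms. Here we express cuspidality by $n^2$ linear equations in Hecke operators and add their squared residuals to the Laplacian. The equations say that the Rankin--Selberg square of a cusp form has just one simple pole. Lower bounds of the kind proved by Brumley \cite{Bru} show that all other automorphic forms in the relevant range violate them by a large margin.

\subsection{Main results and outline of the paper}

Our main results are Theorems \ref{thm:gap}, \ref{thm:conv} and \ref{thm:list}. The method and the known results on which it rests are set out in \S\ref{sec:method}, and the analysis follows in \S\ref{sec:analysis}. Theorem~\ref{thm:gap} shows that a penalty of polynomial size places the cusp forms we seek below all the remaining spectrum. Theorem~\ref{thm:conv} shows that a regularised Galerkin discretisation then converges to them, with exponentially small error at polynomial cost.

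In \S\ref{sec:settings} we deduce Theorem~\ref{thm:list}: all cuspidal representations of analytic conductor at most $Q$ can be tabulated to $D$ digits in time $(QD)^{O(1)}$. We know of no earlier method with these guarantees for any $n\ge3$, or for $n=2$ and general level. Corollary~\ref{cor:sarnak} is the resulting solution of Sarnak's problem. The exponents are large and we report no experiments; these limitations are discussed in \S\ref{sec:conclusions}. Technical proofs are collected in the appendices.

\section{A penalised least-squares method}\label{sec:method}

We fix $n\ge2$ and a number field $F$ of degree $d$, with integers $\mathcal O$ and adeles $\A$. All constants depend only on $F$ and $n$, and time is measured in bit operations.

Give $\mathcal M=M_n(F\otimes\R)$ the norm $|z|^2=\sum_{v\mid\infty}\operatorname{tr}z_vz_v^*$. Let $G$ be the group of $g\in\mathcal M$ with $\prod_{v\mid\infty}|\det g_v|_v=1$, let $\mathfrak g$ be its Lie algebra, and let $K=\prod_{v\mid\infty}K_v$ be the product of the orthogonal and unitary groups. An invertible $z\in\mathcal M$ has a unique positive multiple $z^1\in G$, which identifies
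\[
\mathbb G=\GL_n(\A)/\R_{>0}=G\times\GL_n(\A_f).
\]
Put $\Gamma=\GL_n(F)$, fix a Haar measure giving $\GL_n(\hat{\mathcal O})$ volume one, and write $R$ for right translation on $L^2(\Gamma\backslash\mathbb G)$. Let $\mathfrak F$ be the set of irreducible cuspidal subrepresentations. Each occurs once \cite{Sha}, and every cuspidal representation has a unique twist by a power of $|\det|$ in $\mathfrak F$.

Let $K_1(\fq)\subset\GL_n(\hat{\mathcal O})$ consist of the matrices with last row $(0,\dots,0,1)$ modulo the ideal $\fq$. The finite part $\pi_f$ of a cuspidal representation $\pi$ has nonzero $K_1(\fq)$-fixed vectors exactly when the conductor $\mathfrak f_\pi$ divides $\fq$. For $\fq=\mathfrak f_\pi$ they form a line, spanned by the newvector \cite{JPSS}. The infinitesimal character of $\pi$ is a multiset $(\nu_{\iota,1},\dots,\nu_{\iota,n})$ for each embedding $\iota:F\to\mathbb C$. We write $|\nu|=\max|\nu_{\iota,j}|$ and define the analytic conductor as
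\[
C(\pi)=\Nm\mathfrak f_\pi\prod_{\iota,j}(1+|\nu_{\iota,j}|).
\]
This agrees with \cite{Lee} in the case considered there, and with \cite{IS} up to a bounded factor.

\subsection{Mathematical setting}

From now on $Q\ge2$ is an integer, $\fq$ is an ideal of norm $q\le Q$, and $\mathcal H$ is the space of $K_1(\fq)$-fixed vectors in $L^2(\Gamma\backslash\mathbb G)$. We use four standard results.

\paragraph{Spectral decomposition \cite{Lan,MW}.} The orthogonal complement of the cusp forms is a direct integral of unitary representations $\Pi$. Each is a subquotient of the representation induced from
\begin{equation}\label{eq:data}
\sigma_1|\det|^{a_1}\otimes\dots\otimes\sigma_r|\det|^{a_r},\qquad a_j\in\tfrac12\mathbb Z,\qquad \max_ja_j=-\min_ja_j\le\tfrac{n-1}2,
\end{equation}
where $r\ge2$ and the $\sigma_j$ are unitary cuspidal representations whose degrees add up to $n$. We regard $\Pi\in\mathfrak F$ as the case $r=1$.

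\paragraph{Reduction theory \cite{God}.} There are $c>0$ and a compact set $\Omega=\Omega_\infty\times\Omega_f\subset\mathbb G$ such that $\mathbb G=\Gamma\mathfrak S$. Here $\mathfrak S$ is the union of the sets $a\Omega$ over positive real matrices $a=\operatorname{diag}(a_1,\dots,a_n)\in G$ with all $a_i/a_{i+1}\ge c$. We take $\Omega_f$ right invariant under $\GL_n(\hat{\mathcal O})$.

\paragraph{Hecke operators \cite[Chapters I, V]{Mac}.} Let $\bl=(\lambda_\fp)_{\fp\nmid\fq}$ be a family of partitions with at most $n$ parts, almost all empty. Put $\Nm\bl=\prod\Nm\fp^{|\lambda_\fp|}$, and let $s_\bl(\Pi)$ be the product of the Schur polynomials $s_{\lambda_\fp}$ in the Satake parameters of $\Pi$. There is an explicit Hecke operator $S_\bl$ on $\mathcal H$ acting on $\Pi$ by $s_\bl(\Pi)$. Indeed, let $h_k$ be $\Nm\fp^{-k(n-1)/2}$ times the indicator function of the $\fp$-integral matrices with determinant of valuation $k$. It acts by the complete symmetric polynomial of degree $k$, so the factor of $S_\bl$ at $\fp$ is the $n\times n$ determinant $\det(h_{\lambda_{\fp,i}-i+j})$. In particular $\|S_\bl\|\le\Nm\bl^{O(1)}$. By Cauchy's identity,
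\begin{equation}\label{eq:cauchy}
L(s,\Pi,\Pi'):=\sum_\bl\frac{s_\bl(\Pi)\overline{s_\bl(\Pi')}}{\Nm\bl^s}=\prod_{j,k}L(s+a_j+a'_k,\sigma_j,\sigma'_k),
\end{equation}
where $L(s,\sigma,\sigma')$ is $L(s,\sigma\times\tilde\sigma')$ without its factors at $\infty$ and at the primes dividing $\fq$.

\medskip
To state the fourth result we need to know which $\sigma_j$ can occur. Let $\Delta=-\sum Z_i^2$ for an orthonormal basis $Z_i$ of $\mathfrak g$, and define $\Delta_K$ in the same way for the Lie algebra of $K$. Both are essentially self-adjoint \cite{Nel}, $0\le\Delta_K\le\Delta$, and the eigenvalues of $\Delta_K$ lie in $\frac12\mathbb Z$. The Casimir operator $\Delta-2\Delta_K$ is scalar on each $\Pi$, so $\Delta$ is scalar on each $K$-type of $\Pi$.

\begin{lemma}\label{lem:arch}
There are integers $C_0,C_1\geq 1$ such that the following hold with $T=C_0Q^2$.
\begin{enumerate}
\item[(i)] If $\pi\in\mathfrak F$ has $|\nu|\le Q$, then $\Delta$ has an eigenvalue at most $T$ on $\pi$.
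\item[(ii)] If $f\in\Pi$ lies in the $K$-types on which $\Delta\le T+2$, then $\|Z_1\cdots Z_jf\|\le(C_1(Q+j))^j\|f\|$ for all unit vectors $Z_1,\dots,Z_j\in\mathfrak g$.
\item[(iii)] If some such $f\ne0$ is fixed by $K_1(\fq)$, then each $\sigma_j$ in \eqref{eq:data} belongs to the set $\mathcal S$ of unitary cuspidal representations of degree at most $n$ with conductor dividing $\fq$ and $|\nu|\le C_1Q$.
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix~\ref{app:arch}.\end{proof}

\paragraph{Rankin--Selberg theory (see \cite[\S1]{Bru} and its references).} For $\sigma,\sigma'\in\mathcal S$ the Euler product $L(s,\sigma,\sigma')$ converges absolutely in $\Re s>1$. Put
\[
H(s,\sigma,\sigma')=\begin{cases}(s-1-i\tau)L(s,\sigma,\sigma'),&\text{if }\sigma'\cong\sigma|\det|^{i\tau}\text{ with }\tau\in\R,\\ L(s,\sigma,\sigma'),&\text{otherwise.}\end{cases}
\]
In the first case $\tau=O(Q)$. The function $H$ is entire, and
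\begin{equation}\label{eq:convex}
|H(s,\sigma,\sigma')|\le(Q+|s|)^{O(1)},\qquad\Re s\ge-2n.
\end{equation}
This is the preconvex bound; removing the Euler factors at $\fq$ costs a factor $q^{O(1)}$.

\subsection{From cuspidality to a regularised Galerkin system}\label{sec:system}

Our target is the finite-dimensional space $E\subset\mathcal H$ spanned by the cuspidal eigenfunctions of $\Delta$ with eigenvalue at most $T+2$. Let $B$ be a large constant integer. For a polynomial $p(s)=\sum_{i\le n^2}p_i(s+1)^i$ put
\[
w_p(x)=\frac1{2\pi i}\int_{\Re s=2n}\frac{p(s)x^s}{(s+1)^B}\,ds=\frac1x\sum_ip_i\frac{(\log_+x)^{B-i-1}}{(B-i-1)!},
\]
which vanishes for $x\le1$. For an integer $X$ to be chosen, define the self-adjoint operators
\begin{equation}\label{eq:A}
\mathcal D_k=\sum_{\Nm\bl\le X}w_{(s-1)^k}(X/\Nm\bl)\,S_\bl^*S_\bl,\qquad\mathcal A=1+\Delta+\sum_{k=1}^{n^2}\mathcal D_k^2.
\end{equation}
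Thus $\mathcal A$ imposes the equations $\mathcal D_kf=0$ in the least-squares sense. It preserves $E$.

\begin{example}
Let $F=\mathbb Q$, $n=2$ and $q=1$. For a cusp form, $(s-1)L(s,\pi,\pi)$ is entire, so the eigenvalue of $\mathcal D_1$ tends to zero as $X\to\infty$. For an Eisenstein series, $L(s,\Pi,\Pi)=\zeta(s)^2\zeta(s+2it)\zeta(s-2it)$. A pole at $s=1$ survives and contributes a term of size $X$.
\end{example}

The discretisation has one parameter, an integer $J\ge Q$, which we always take larger than a suitable constant. Let $\rho=1/(C_2Q)$ for a large integer $C_2$, and put
\[
\kappa(z)=\left(1-\rho^{-2}|z-1|^2\right)_+^{3J},\qquad\psi_z(g)=\kappa(g^{-1}z),\qquad z\in\mathcal M,\ g\in G.
\]
For invertible $z$ and $y\in\GL_n(\A_f)$ we form the Poincar\'e series
\[
\phi_{z,y}(g)=\sum_{\gamma\in\Gamma}\psi_z(\gamma^1g_\infty)\,\mathbf 1_{yK_1(\fq)}(\gamma g_f)\in\mathcal H.
\]
The \textit{trial functions} are the $\phi_{z,y}$ with $y\in\Omega_f/K_1(\fq)$ and with $z$ on the cubic grid of spacing $h$ in $\mathcal M$, subject to $|z^{\pm1}|\le2Y$. The integers $Y$ and $1/h$ are of size $J^{O(1)}$ and are fixed in \S\ref{sec:approx}, so there are $J^{O(1)}$ trial functions.

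Let $\Phi\bm c$ be their linear combination with coefficient vector $\bm c$. They need not be independent, so we regularise with $\eta=2^{-J}$ and form the matrices
\begin{equation}\label{eq:W}
\mathsf A=\Phi^*\mathcal A\Phi+\eta I,\qquad\mathsf W=\mathsf A^{-1/2}\,\Phi^*\Phi\,\mathsf A^{-1/2}.
\end{equation}
The method consists of computing the dominant spectral subspace of $\mathsf W$. We shall need further inner products when we read off local data.

\begin{definition}[Admissible operators]
A test point of size $D$ consists of a place $v$, archimedean or of norm at most $D$, and $g\in\GL_n(F_v)$ with entries in $F$. We require that $g$ is written with at most $D$ digits and that the entries of $g^{\pm1}$ have absolute value at most $D$ at $v$. An operator is admissible if it is one of the following:
\begin{itemize}
\item $R(g)$ for a test point of size $J$;
\item a fixed element of the enveloping algebra of $\mathfrak g$;
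\item a product of at most four operators $S_\bl$ or $S_\bl^*$ with $\Nm\bl\le J^{O(1)}$.
\end{itemize}
\end{definition}

\begin{lemma}[Matrix assembly]\label{lem:assembly}
Let $\mathcal T$ be admissible and let $\phi,\phi'$ be trial functions. Then $\|\mathcal T\phi\|,\|\mathcal T^*\phi\|\le J^{O(1)}$. For any constant $C$, the number $\langle\mathcal T\phi,\phi'\rangle$ can be computed to within $2^{-CJ}$ in time $J^{O(1)}$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:quad}.\end{proof}

\section{Convergence analysis of the penalised least-squares method}\label{sec:analysis}

We first show that $E$ contains the bottom of the spectrum of $\mathcal A$, and then that the trial functions approximate $E$ with small coefficients. Convergence follows from these two facts.

\subsection{A spectral gap above the cusp forms}

For $\Pi,\Pi'$ as in \eqref{eq:data} with all constituents in $\mathcal S$, let
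\[
\Sigma_p(\Pi,\Pi')=\sum_\bl w_p(X/\Nm\bl)\,s_\bl(\Pi)\overline{s_\bl(\Pi')}.
\]
Insert the integral for $w_p$ and move the contour to $\Re s=-1/4$. The poles of \eqref{eq:cauchy} have real parts in $\frac12\mathbb Z$, so they stay away from this line. Once $B$ is large enough, \eqref{eq:convex} gives
\begin{equation}\label{eq:shift}
\Sigma_p(\Pi,\Pi')=\sum_{\Re s>-1/4}\operatorname{Res}\frac{p(s)L(s,\Pi,\Pi')X^s}{(s+1)^B}+O\left(Q^{O(1)}X^{-1/4}\max_i|p_i|\right).
\end{equation}
This fixes $B$. The next lemma is essentially due to Brumley \cite{Bru}. Since we need it for partial $L$-functions and for pairs of twists, we include a proof along his lines.

\begin{lemma}\label{lem:lower}
\textup{(i)} For $\sigma,\sigma'\in\mathcal S$ and $s\in\{1,\frac32,2,\dots,2n\}$ we have $|H(s,\sigma,\sigma')|\ge Q^{-O(1)}$.

\textup{(ii)} For distinct $\pi,\pi'\in\mathfrak F\cap\mathcal S$ there is $\bl$ with $\Nm\bl\le Q^{O(1)}$ and $|s_\bl(\pi)-s_\bl(\pi')|\ge Q^{-O(1)}$.
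\end{lemma}
\begin{proof}See Appendix~\ref{app:lower}.\end{proof}

\begin{theorem}[Spectral gap]\label{thm:gap}
If $X$ is a sufficiently large fixed power of $Q$, then
\[
\sum_k\mathcal D_k^2\le\tfrac14\quad\text{on }E,\qquad\qquad\mathcal A\ge T+3\quad\text{on }E^\perp.
\]
\end{theorem}
\begin{proof}
On the $K_1(\fq)$-fixed vectors of $\Pi$ the penalty $\sum_k\mathcal D_k^2$ is the scalar
\[
\beta(\Pi)=\sum_{k=1}^{n^2}\Sigma_{(s-1)^k}(\Pi,\Pi)^2.
\]
We have $\mathcal A\ge T+3$ on every $K$-type with $\Delta>T+2$. By Lemma~\ref{lem:arch}(iii) it therefore suffices to consider $\Pi$ with constituents in $\mathcal S$, and to show that $\beta(\Pi)\le\frac14$ if $r=1$ and $\beta(\Pi)\ge T+2$ if $r\ge2$.

If $r=1$ and $p=(s-1)^k$, there are no residues in \eqref{eq:shift}. Hence $\beta(\Pi)\le Q^{O(1)}X^{-1/2}$.

Now let $r\ge2$ and write
\[
L(s,\Pi,\Pi)=\frac{H_\Pi(s)}{\prod_{i=1}^u(s-s_i)},\qquad H_\Pi(s)=\prod_{j,k}H(s+a_j+a_k,\sigma_j,\sigma_k).
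\]
There is one $s_i=O(Q)$ for each ordered pair $(j,k)$ with $\sigma_k\cong\sigma_j|\det|^{i\tau}$ for some $\tau$, so $u\le n^2$. The pair $(j,j)$ gives $1-2a_j$. With $a=\max_ja_j$ we may thus assume that $s_1=1+2a$, and that $s_2=1$ if $a=0$. Put
\[
p(s)=\prod_{i\ge2}(s-s_i)\quad\text{if }a=0,\qquad p(s)=(s-1)\prod_{i\ge2}(s-s_i)\quad\text{if }a>0.
\]
In both cases $p(1)=0$. So $p$ is a combination of the $(s-1)^k$, $1\le k\le n^2$, with coefficients at most $Q^{O(1)}$, and
\[
|\Sigma_p(\Pi,\Pi)|\le Q^{O(1)}\beta(\Pi)^{1/2}.
\]
On the other hand, $p(s)L(s,\Pi,\Pi)$ has only a simple pole at $s_1\ge1$, with residue of modulus at least $|H_\Pi(s_1)|$. Every number $s_1+a_j+a_k$ lies in $\{1,\frac32,\dots,2n\}$. Hence Lemma~\ref{lem:lower}(i) and \eqref{eq:shift} give
\[
|\Sigma_p(\Pi,\Pi)|\ge Q^{-O(1)}X-Q^{O(1)}X^{-1/4}.
\]
Both required bounds on $\beta$ follow when $X$ is a large enough power of $Q$.
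\end{proof}

\begin{remark}
The poles $s_i$ can be arbitrarily close to each other as $\Pi$ varies, and their residues may then cancel. Using $n^2$ equations allows us to remove all poles but one, without the operator having to know where they are.
\end{remark}

\subsection{Exponential approximation with small coefficients}\label{sec:approx}

We fix $X$ as in Theorem~\ref{thm:gap}. The following uniform version of the rapid decay of cusp forms determines $Y$.

\begin{lemma}\label{lem:decay}
There is $Y=J^{O(1)}$ such that $|f(g)|\le2^{-J}\|f\|$ for all $f\in E$ and all $g\in\mathfrak S$ with $\max(|g_\infty|,|g_\infty^{-1}|)>Y$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:arch}.\end{proof}

The grid spacing is determined by polynomial interpolation in the parameter $z$.

\begin{lemma}\label{lem:interp}
There is $h=J^{-O(1)}$ with the following property. For $x\in G$ with $|x^{\pm1}|\le Y$ and $y\in\Omega_f$ there is a vector $\bm c(x,y)$, depending measurably on $(x,y)$, such that $|\bm c(x,y)|\le J^{O(1)}$ and $\|\phi_{x,y}-\Phi\bm c(x,y)\|\le J^{O(1)}2^{-J}$.
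\end{lemma}
\begin{proof}See Appendix~\ref{app:quad}.\end{proof}

\begin{proposition}\label{prop:approx}
Write $\|u\|_{\mathcal A}^2=\langle\mathcal Au,u\rangle$. For every $f\in E$ there is $\bm c$ with
\[
\|f-\Phi\bm c\|_{\mathcal A}^2+\eta|\bm c|^2\le J^{O(1)}\eta\,\|f\|^2.
\]
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the average of $R(g)$ over $G\times K_1(\fq)$ with weight $\kappa(g_\infty)$. It is a contraction on $L^2(\Gamma\backslash\mathbb G)$. The total weight $V=\operatorname{vol}K_1(\fq)\int_G\kappa$ is at least $J^{-O(1)}$, because $\kappa\ge\frac12$ within distance $\rho/J$ of the identity.

Since $\kappa$ is invariant under conjugation by $K$, the operator $\mathcal K$ preserves each $K$-type of each $\pi$, and hence preserves $E$. For $g\in G$ in the support of $\kappa$ and $u\in E$, Lemma~\ref{lem:arch}(ii) gives $\|R(g)u-u\|\le O(\rho Q)\|u\|\le\frac12\|u\|$ if $C_2$ is large. Therefore $f=\mathcal Kf'$ with $f'\in E$ and $\|f'\|\le2\|f\|$. Unfolding over a fundamental domain $\mathcal F\subset\mathfrak S$ for $\Gamma$ gives
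\[
f=V^{-1}\int_{\mathcal F}f'(x)\,\phi_{x_\infty,x_f}\,dx.
\]

Let $\mathcal F_0$ be the part of $\mathcal F$ where $|x_\infty^{\pm1}|\le Y$. The integral over $\mathcal F\setminus\mathcal F_0$ is $\mathcal K$ applied to a function of norm $O(2^{-J})\|f\|$, by Lemma~\ref{lem:decay} and the finite volume of $\mathcal F$. By Lemma~\ref{lem:interp}, the vector $\bm c=V^{-1}\int_{\mathcal F_0}f'(x)\bm c(x_\infty,x_f)\,dx$ thus satisfies
\[
|\bm c|\le J^{O(1)}\|f\|,\qquad\|f-\Phi\bm c\|\le J^{O(1)}\eta\|f\|.
\]
Moreover $\|\mathcal A(f-\Phi\bm c)\|\le J^{O(1)}\|f\|$ by Lemma~\ref{lem:assembly}. The claim follows from $\|u\|_{\mathcal A}^2\le\|u\|\|\mathcal Au\|$.
\end{proof}

\subsection{Convergence of the discrete spectral subspace}

Regularisation does no harm when good approximations with small coefficients exist, a principle familiar from frame approximation (see Adcock \& Huybrechs \cite{AH}). Together with the spectral gap it gives convergence without spurious solutions.

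\begin{theorem}[Exponential convergence]\label{thm:conv}
In time $J^{O(1)}$ one can compute $T_0\in[T+\frac32,T+2]$ and vectors $\bm c_1,\dots,\bm c_N$ of norm at most $J^{O(1)}$ with the following property. The spectral subspace $E_0$ of $\mathcal A$ for the interval $[1,T_0)$ lies in $E$, and it has an orthonormal basis $f_1,\dots,f_N$ with
\[
\|f_i-\Phi\bm c_i\|\le J^{O(1)}2^{-J/2}.
\]
\end{theorem}
\begin{proof}
Let $\mathcal R=\Phi\mathsf A^{-1}\Phi^*$. It has the same nonzero eigenvalues as $\mathsf W$. For $f\in\mathcal H$, completing the square gives
\[
\min_{\bm c}\left(\|\mathcal A^{-1}f-\Phi\bm c\|_{\mathcal A}^2+\eta|\bm c|^2\right)=\langle(\mathcal A^{-1}-\mathcal R)f,f\rangle,
\]
with minimiser $\bm c=\mathsf A^{-1}\Phi^*f$. Hence $0\le\mathcal R\le\mathcal A^{-1}\le1$. For $f\in E$, Proposition~\ref{prop:approx} applied to $\mathcal A^{-1}f$ bounds both terms of the minimum:
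\begin{equation}\label{eq:two}
\|\mathcal Rf-\mathcal A^{-1}f\|\le J^{O(1)}\eta^{1/2}\|f\|,\qquad|\mathsf A^{-1}\Phi^*f|\le J^{O(1)}\|f\|.
\end{equation}
Let $P_E$ be the orthogonal projection onto $E$. By \eqref{eq:two}, $\mathcal R$ is within $J^{O(1)}\eta^{1/2}$ in norm of
\[
\mathcal R_0=\mathcal A^{-1}P_E+(1-P_E)\mathcal R(1-P_E).
\]
By Theorem~\ref{thm:gap} the second block has norm at most $1/(T+3)$.

The matrix $\mathsf W$ has $J^{O(1)}$ eigenvalues, so we can choose $T_0\in[T+\frac32,T+2]$ with $1/T_0$ at distance at least $J^{-O(1)}$ from all of them. The spectral projection $P_0$ of $\mathcal R_0$ above $1/T_0$ has range $E_0\subset E$. By the resolvent formula, the corresponding projection $P$ of $\mathcal R$ satisfies $\|P-P_0\|\le J^{O(1)}\eta^{1/2}<1$. In particular the two have the same rank $N$.

Let $\bm w_i$ be orthonormal eigenvectors of $\mathsf W$ for the eigenvalues $t_i>1/T_0$, and put $\bm c_i=t_i^{-1/2}\mathsf A^{-1/2}\bm w_i$. The functions $u_i=\Phi\bm c_i$ form an orthonormal basis of the range of $P$. Orthonormalising the $P_0u_i$ gives the required $f_i$. To bound the coefficients, write
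\[
t_i\bm c_i=\mathsf A^{-1}\Phi^*u_i=\mathsf A^{-1}\Phi^*f_i+\mathsf A^{-1}\Phi^*(u_i-f_i).
\]
The first term is at most $J^{O(1)}$ by \eqref{eq:two}. So is the second, since $\|\mathsf A^{-1}\Phi^*\|\le\|\mathsf A^{-1/2}\|\,\|\mathcal R\|^{1/2}\le\eta^{-1/2}$.

It remains to consider the cost. The conclusions are unaffected by a unitary recombination of the $\bm c_i$ and by errors of size $2^{-J}$ in them. So we only need $\mathsf A^{-1/2}\mathsf W^{-1/2}$ applied to some orthonormal basis of the spectral subspace of $\mathsf W$ above the gap. Because $\mathsf A\ge2^{-J}$ and the gap is at least $J^{-O(1)}$, errors in the matrix entries are amplified by at most $2^{O(J)}$. Lemma~\ref{lem:assembly} supplies the entries to this accuracy, and the remaining Hermitian linear algebra with $O(J)$ digits takes time $J^{O(1)}$.
\end{proof}

\section{The method in specific settings}\label{sec:settings}

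\subsection{Cusp forms of bounded analytic conductor}

Satake parameters describe a local component only when it is unramified. To treat all places alike we use a canonical matrix coefficient.

\begin{definition}
Let $\pi_v$ be an irreducible generic unitary representation of $\GL_n(F_v)$. Let $P_v$ be the orthogonal projection onto the line of newvectors if $v$ is finite, and onto the lowest eigenspace of the Casimir operator of $K_v$ if $v$ is archimedean. We put
\[
\theta_{\pi_v}(g)=\operatorname{tr}(P_v\pi_v(g))/\operatorname{tr}P_v.
\]
\end{definition}

The function $\theta_{\pi_v}$ is positive definite and its GNS representation is a multiple of $\pi_v$, so it determines $\pi_v$. For unramified $\pi_v$ it is the usual spherical function.

\begin{theorem}[Tabulation in polynomial time]\label{thm:list}
There is a deterministic algorithm which, given integers $Q,D\ge2$, runs in time $(QD)^{O(1)}$ and outputs a list of distinct members of $\mathfrak F$. The list contains every $\pi$ with $C(\pi)\le Q$ and none with $C(\pi)>Q+2^{-D}$. For each $\pi$ it records
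\begin{enumerate}
\item[(a)] the conductor $\mathfrak f_\pi$;
\item[(b)] the infinitesimal character, to within $2^{-D}$;
\item[(c)] the Satake parameters at all $\fp\nmid\mathfrak f_\pi$ with $\Nm\fp\le D$, to within $2^{-D}$;
\item[(d)] data from which $\theta_{\pi_v}(g)$ can be evaluated at any test point of size $D$, to within $2^{-D}$ and in time $(QD)^{O(1)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $J=C(Q+D)$ with $C$ large, and apply Theorem~\ref{thm:conv} for each $\fq$ of norm at most $Q$. Put $u_i=\Phi\bm c_i$. For admissible $\mathcal T$, Lemmas \ref{lem:arch}(ii) and \ref{lem:assembly} give
\begin{equation}\label{eq:entries}
|\langle\mathcal Tu_i,u_j\rangle-\langle\mathcal Tf_i,f_j\rangle|\le\|u_i-f_i\|\|\mathcal T^*u_j\|+\|\mathcal Tf_i\|\|u_j-f_j\|\le J^{O(1)}2^{-J/2}.
\end{equation}
So we know the compression of $\mathcal T$ to $E_0$ to this accuracy.

On each $\pi$ the operator $\mathcal A$ is $2\Delta_K$ plus a scalar. Hence
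\[
E_0=\bigoplus_\pi W_\pi\otimes\pi_f^{K_1(\fq)},
\]
where $W_\pi$ is the sum of the eigenspaces of $\Delta_K$ in $\pi_\infty$ below some threshold. Every $\pi$ with $\mathfrak f_\pi\mid\fq$ and $|\nu|\le Q$ occurs. Indeed, by Lemma~\ref{lem:arch}(i) and Theorem~\ref{thm:gap}, $\mathcal A$ has an eigenvalue at most $T+\frac54$ on it.

\textit{Separating the representations.} Consider the commuting Hermitian operators on $E_0$ given by $\Delta_K$ and by the real and imaginary parts of the $S_\bl$ in the range of Lemma~\ref{lem:lower}(ii). Each joint eigenspace belongs to one $\pi$ and one eigenvalue of $\Delta_K$. Distinct joint eigenvalues differ by at least $\delta=Q^{-O(1)}$ in some coordinate.

Divide the spectrum of each operator into clusters of diameter less than $\delta$ that are at least $\delta/(4N)$ apart, and compute the corresponding spectral projections. Multiply these together, one operator at a time, discarding products of rank zero. At most $N$ products remain at each stage. The final ones are the projections onto the joint eigenspaces, and their errors are still $J^{O(1)}2^{-J/2}$. Lemma~\ref{lem:lower}(ii) lets us group them by $\pi$. In each group we keep the projection $P_\pi$ with the least eigenvalue of $\Delta_K$.

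\textit{Unramified data.} By \eqref{eq:entries} we can compute $\operatorname{tr}(P_\pi\mathcal T)/\operatorname{tr}P_\pi$ for admissible $\mathcal T$. Taking central elements of the enveloping algebra, and the $S_\bl$ with a single column at a single prime, we obtain the elementary symmetric functions of the infinitesimal character and of the Satake parameters. Their roots follow to within $J^{O(1)}2^{-J/(2n)}$, which is ample for (b) and (c).

\textit{Conductors.} Among the $\pi$ found at level $\fq$, consider those for which the computed value of $\Nm\fq\prod(1+|\nu_{\iota,j}|)$ is at most $Q+2^{-D-1}$. They have $|\nu|\le Q$, so they are found at every level in our range that is divisible by $\mathfrak f_\pi$. We output such a $\pi$ exactly when it was not found at a proper divisor of $\fq$, which Lemma~\ref{lem:lower}(ii) allows us to test. Then $\fq=\mathfrak f_\pi$, which gives (a) and the stated contents of the list.

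\textit{Local components.} For $\fq=\mathfrak f_\pi$ we have $P_\pi=\bigotimes_vP_v$. Thus $\theta_{\pi_v}(g)=\operatorname{tr}(P_\pi R(g))/\operatorname{tr}P_\pi$, which gives (d).
\end{proof}

In particular, the Laplace and Hecke eigenvalues of any Hecke--Maass cusp form for $\SL_n(\mathbb Z)$ are polynomial-time computable numbers.

\subsection{The approximate converse problem}

Like Lee \cite{Lee}, we understand Sarnak's problem to concern cuspidal representations. Its statement leaves the distance unspecified. Let $S$ be a finite set of places. For $v\in S$ let $\sigma_v$ be an irreducible generic unitary representation and let $\mathcal G_v\subset\GL_n(F_v)$ be any finite set of test points. We put
\[
\operatorname{dist}(\pi,\sigma)=\max_{v\in S}\,\max_{g\in\mathcal G_v}|\theta_{\pi_v}(g)-\theta_{\sigma_v}(g)|.
\]

\begin{corollary}\label{cor:sarnak}
Suppose that there are at most $D$ test points, all of size $D$, and that $\varepsilon\in[0,2]$ and the values $\theta_{\sigma_v}(g)$ are given to within $2^{-D-3}$. There is a deterministic algorithm running in time $(QD)^{O(1)}$ that does one of the following:
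\begin{itemize}
\item it outputs some $\pi\in\mathfrak F$ with $C(\pi)\le Q+2^{-D}$ and $\operatorname{dist}(\pi,\sigma)\le\varepsilon+2^{-D}$;
\item it correctly reports that no $\pi\in\mathfrak F$ has $C(\pi)\le Q$ and $\operatorname{dist}(\pi,\sigma)\le\varepsilon$.
\end{itemize}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:list} with $D+3$ in place of $D$. For each $\pi$ in the list this gives $\operatorname{dist}(\pi,\sigma)-\varepsilon$ with error less than $2^{-D-1}$. Output $\pi$ if the computed value is at most $2^{-D-1}$, and report that there is none if this never happens.
\end{proof}

\begin{remark}
Some margin such as $2^{-D}$ is unavoidable when the input is known only approximately. The same proof applies to other distances formed from the data (a)--(d). This includes Lee's distance, which compares Casimir and Hecke eigenvalues.
\end{remark}

\section{Conclusions and future research}\label{sec:conclusions}

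We have shown that the cuspidal spectrum of $\GL(n)$ over a number field can be computed completely and with guaranteed accuracy, at a cost polynomial in the analytic conductor and the number of digits. Arithmetic enters the convergence analysis through Theorem~\ref{thm:gap}, which turns embedded eigenvalues into the lowest eigenvalues of an explicit operator.

The result is theoretical. The algorithm contains finitely many constants depending on $F$ and $n$, which we have not evaluated, and in its present form it will not compete with the methods of \cite{Hej,Bian,FKL}. A natural next step is to make Theorem~\ref{thm:gap} explicit for $\SL_3(\mathbb Z)$ and use it to certify the known numerical examples. We have also described ramified and non-spherical components by matrix coefficients, and have not converted these into Langlands parameters. Finally, an extension to other reductive groups would need a replacement for the Rankin--Selberg characterisation of cuspidality.

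\appendix

\section{Archimedean estimates and decay in the cusp}\label{app:arch}

\begin{proof}[Proof of Lemma~\ref{lem:arch}]
By the triangle inequality, the norm of $\Delta_K^{1/2}$ on a tensor product of finite-dimensional representations of $K$ is at most the sum of its norms on the factors. Write $\Delta=\omega+2\Delta_K$ on $\Pi$, with $\omega$ a scalar.

(i) Here $\omega=O(Q^2)$. Each archimedean $\pi_v$ is generic, hence fully induced from characters and discrete series of $\GL_2(\R)$ \cite{Vog}. Under the maximal compact subgroup of the Levi factor, the inducing representation has a type with weights $O(Q)$. This type occurs in a tensor power of $F_v^n\otimes_\R\mathbb C$ of order $O(Q)$. By Frobenius reciprocity $\pi_v$ has a $K_v$-type in the same tensor power, and there $\Delta_K=O(Q^2)$. This fixes $C_0$.

(ii) We may assume $f\neq0$. Then $\omega\le T+2$, and $\Delta_K\le T+2$ on the $K$-types of $f$. The vector $f'=Z_2\cdots Z_jf$ lies in $K$-types that occur in their tensor products with $\mathfrak g^{\otimes(j-1)}$, and on these $\Delta=O((Q+j)^2)$. Now use $\|Z_1f'\|^2\le\langle\Delta f',f'\rangle$ and induction.

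(iii) The $i$-th elementary symmetric function of $(\nu_{\iota,j})_j$ is the eigenvalue of a central element of order at most $i$. It is $O(Q^i)$ by (ii), so $|\nu|=O(Q)$. The same bound holds for each $\sigma_j$, since the infinitesimal character of $\Pi$ is the union of those of the $\sigma_j|\det|^{a_j}$.

Next fix a prime $\fp$. The representation induced from \eqref{eq:data} at $\fp$ has a nonzero $K_1(\fq)$-fixed vector $\varphi$, and $\varphi(k)\ne0$ for some $k\in\GL_n(\mathcal O_\fp)$. The vector $\varphi(k)$ is fixed by the elements of the Levi factor in $kK_1(\fq)k^{-1}$. This group is the stabiliser modulo $\fq$ of a row vector. The $j$-th block of that row vector is a multiple of a primitive vector, whose stabiliser modulo $\fq$ is conjugate to the group $K_1(\fq)$ of the block. So $\sigma_j$ has a nonzero vector fixed by $K_1(\fq)$, and its conductor divides $\fq$.
\end{proof}

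By orthogonality of distinct cuspidal representations, (ii) holds for every $f\in E$.

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Let $x_f\in\Omega_f$ and $|x_\infty^{\pm1}|\le M$, and let $U$ be a fixed compact neighbourhood of $1$ in $G$. The map $xUK_1(\fq)\to\Gamma\backslash\mathbb G$ is at most $(2M)^{O(1)}$-to-one, since the relevant $\gamma$ have bounded denominators and entries $O(M^2)$. Sobolev's inequality on $U$ therefore gives, for smooth $\varphi\in\mathcal H$,
\begin{equation}\label{eq:sob}
|\varphi(x)|\le(QM)^{O(1)}\max_{j\le\dim G}\ \max_{|Z_i|=1}\|Z_1\cdots Z_j\varphi\|.
\end{equation}

Let $g\in a\Omega$, and let $t=a_i/a_{i+1}$ be the largest of these ratios. Then $|g_\infty^{\pm1}|\le(2+t)^{O(1)}$, so it suffices to prove the bound when $t$ exceeds a fixed power of $J$. For an $i\times(n-i)$ matrix $\xi$ put $u(\xi)=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$. The function $\xi\mapsto f(u(\xi)g)$ is invariant under translation by matrices over $F$ and over $m_0q\hat{\mathcal O}$, where the integer $m_0$ depends only on $\Omega_f$. By strong approximation and cuspidality, its restriction to matrices over $F\otimes\R$ is periodic modulo $m_0q\mathcal O$ and has mean zero. Its Fourier series shows that $|f(g)|$ is at most $O(q)^J$ times the supremum of its $J$-th derivatives in unit directions.

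The derivative in the direction $\xi$ is the right derivative along $g_\infty^{-1}\left(\begin{smallmatrix}0&\xi\\0&0\end{smallmatrix}\right)g_\infty$, which has norm $O(|\xi|/t)$. Applying \eqref{eq:sob} over one period, together with Lemma~\ref{lem:arch}(ii), we get
\[
|f(g)|\le(Jt)^{O(1)}\left(CJ^2/t\right)^J\|f\|
\]
for a constant $C\geq1$. If $t\ge(CJ^2)^2$, this is at most $t^{O(1)-J/2}\|f\|\le2^{-J}\|f\|$.
\end{proof}

\section{Lower bounds for Rankin--Selberg $L$-functions}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\Pi$ be $\sigma$, or the representation induced from $\sigma\otimes\sigma'$, and let $n'\le2n$ be its degree. Formulas \eqref{eq:cauchy} and \eqref{eq:shift} hold for $\Pi$, using partitions with at most $n'$ parts. Let $\ell\equiv1\pmod q$ be a positive integer, and let $\lambda_\fp$ have $n'$ parts equal to $\operatorname{ord}_\fp\ell$. Then $\Nm\bl=\ell^{n'd}$, and $|s_\bl(\Pi)|=1$ because the central character is unitary. All terms of $\Sigma_1(\Pi,\Pi)$ are nonnegative, so for $X=2\ell^{n'd}$,
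\begin{equation}\label{eq:pos}
\Sigma_1(\Pi,\Pi)\ge w_1(2)>0.
\end{equation}
Choose $\ell=Q^{O(1)}$ so that the error in \eqref{eq:shift} for $p=1$ is at most $w_1(2)/2$. The sum of the residues is then bounded below by a positive constant, and $X=Q^{O(1)}$.

(i) For $\Pi=\sigma$ the only residue is $2^{-B}XH(1,\sigma,\sigma)$, so $|H(1,\sigma,\sigma)|\ge Q^{-O(1)}$. If $\sigma'\cong\sigma|\det|^{i\tau}$, then $H(1,\sigma,\sigma')=H(1-i\tau,\sigma,\sigma)$. By \eqref{eq:convex} and Cauchy's estimate, the lower bound persists for $|\tau|\le Q^{-C}$ with $C$ a large constant.

In all other cases take $\Pi$ induced from $\sigma\otimes\sigma'$, and put $\mu=|L(1,\sigma,\sigma')|=|L(1,\sigma',\sigma)|$. The function
\[
L(s,\Pi,\Pi)=L(s,\sigma,\sigma)L(s,\sigma',\sigma')\cdot L(s,\sigma,\sigma')L(s,\sigma',\sigma)
\]
has at most a double pole at $s=1$. The residue there in \eqref{eq:shift} is a combination of the value and the derivative of the product of the last two factors, so it is at most $\mu Q^{O(1)}$. If $\sigma'\cong\sigma|\det|^{i\tau}$ with $|\tau|>Q^{-C}$, there are also at most simple poles at $1\pm i\tau$. Their residues contain the factor $L(1\pm i\tau,\sigma,\sigma)$, of modulus $\mu$, so they too are at most $\mu Q^{O(1)}$. Hence $\mu\ge Q^{-O(1)}$, which settles the case $s=1$.

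For real $s\ge\frac32$, expanding the logarithms of the Euler products and using $2|ab|\le|a|^2+|b|^2$ gives
\[
2|\log L(s,\sigma,\sigma')|\le\log L(s,\sigma,\sigma)+\log L(s,\sigma',\sigma')=O(\log Q).
\]

(ii) Distinct members of $\mathfrak F$ are not twists of each other by $|\det|^{i\tau}$, so $L(s,\pi,\pi')$ is entire. By \eqref{eq:shift} and \eqref{eq:pos},
\[
\Big|\sum_{\Nm\bl\le X}w_1(X/\Nm\bl)\,s_\bl(\pi)\,\overline{\big(s_\bl(\pi)-s_\bl(\pi')\big)}\Big|\ge w_1(2)/2.
\]
The number of terms, the weights and the $|s_\bl(\pi)|$ are all at most $Q^{O(1)}$, and the claim follows.
\end{proof}

\section{Quadrature and interpolation}\label{app:quad}

Both remaining lemmas use one derivative bound. Let $u,v,w$ be holomorphic and bounded by $M\ge1$ on the unit disc, with $u,v$ real and at most $1$ on the real axis. For integers $2J<J_1,J_2\le3J$ we have
\begin{equation}\label{eq:bump}
\left|\partial^{2J}\big(w\,u_+^{J_1}v_+^{J_2}\big)(0)\right|\le e^2M\,(2J)!\,(6JM)^{2J}.
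\end{equation}
Indeed, the derivative vanishes unless $u(0),v(0)>0$. In that case Schwarz's lemma gives $|u|,|v|\le1+1/(3J)$ on the disc of radius $1/(6JM)$, and Cauchy's estimate applies to $wu^{J_1}v^{J_2}$.

\begin{proof}[Proof of Lemma~\ref{lem:assembly}]
Say that a function $\varphi$ on $\GL_n(\A_f)$ has height $m$ if it is supported where $my$ and $my^{-1}$ are integral, and is right invariant under the principal congruence subgroup of level $m$. On this set it depends only on $my$ modulo $m^3$, so it is a table with $m^{O(1)}$ entries. Translating, convolving and integrating such functions are finite computations, of cost polynomial in the heights and the precision.

The functions $\phi'$, $\mathcal T\phi$ and $\mathcal T^*\phi$ are Poincar\'e series of products $\psi\otimes\varphi$. Here $\varphi$ has height $J^{O(1)}$, the function $\psi$ is supported where $|x^{\pm1}|\le J^{O(1)}$, and both are bounded by $J^{O(1)}$. Unfolding shows that the inner product of two such series is
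\begin{equation}\label{eq:unfold}
\sum_{\gamma\in\Gamma}\int_G\psi(\gamma^1x)\overline{\psi'(x)}\,dx\int_{\GL_n(\A_f)}\varphi(\gamma y)\overline{\varphi'(y)}\,dy.
\end{equation}
A nonzero term has $m^2\gamma^{\pm1}$ integral, where $m$ is a common height, and $|\gamma^1|\le J^{O(1)}$. The first condition bounds the norm of $\det\gamma$, so $|\gamma|\le J^{O(1)}$. There are therefore $J^{O(1)}$ terms, and we can enumerate them. This also proves the norm bounds.

It remains to evaluate the integral over $G$ when $\psi'=\psi_z$. Substitute $x=z^1\exp\xi$ with $\xi\in\mathfrak g$. Since $C_2$ is large, the support lies in a small ball on which $\exp$ is a chart. The integrand, including the Haar density, is a sum of boundedly many terms $wu_+^{J_1}v_+^{J_2}$ with $3J-O(1)\le J_1,J_2\le3J$. The functions $u,v,w$ are explicit and entire in $\xi$, and \eqref{eq:bump} applies in each coordinate with $M=J^{O(1)}$. By Poisson summation, the trapezoidal rule with step $h'$ has error
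\[
O\left(M(12J^2Mh')^{2J}\right).
\]
A step $h'=J^{-O(1)}$ makes this smaller than any prescribed $2^{-CJ}$. Each of the $J^{O(1)}$ samples is evaluated to $O(J)$ digits in polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
The Lagrange polynomials $l_j$ for the nodes $-J+1,\dots,J$ satisfy $|l_j|\le1$ on $[0,1]$. For $j\le0$ this follows from
\[
l_0(t)=\Big(1-\frac tJ\Big)\prod_{i=1}^{J-1}\Big(1-\frac{t^2}{i^2}\Big),\qquad|l_j(t)|=l_0(t)\,\frac t{t-j}\,\frac{(J-1)!\,J!}{(J-1+j)!\,(J-j)!}\quad(j<0),
\]
and for $j\ge1$ it follows by the symmetry $t\mapsto1-t$.

Interpolate $z\mapsto\psi_z(g)$ at $z=x$, using in each coordinate of $\mathcal M$ the $2J$ grid values centred on the cell of $x$. The weights are independent of $g$, are bounded by $1$, and number $(2J)^{\dim\mathcal M}$. They define $\bm c(x,y)$. If $h$ is a small enough power of $1/J$, all points $z$ of the interpolation cube satisfy $|z^{\pm1}|\le2Y$, so the nodes index trial functions.

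The function $z\mapsto\psi_z(g)$ vanishes on the cube unless $|g^{\pm1}|=O(Y)$. For such $g$, \eqref{eq:bump} holds in each coordinate of $z$, with $v=w=1$ and with $M=J^{O(1)}$ independent of $h$. The remainder formula, applied to one coordinate at a time, bounds the interpolation error by
\[
J^{O(1)}(6J^2Mh)^{2J},
\]
uniformly in $g$. Take $h\le1/(12J^2M)$. The error is supported where $|g^{\pm1}|=O(Y)$, so by \eqref{eq:unfold} its Poincar\'e series has norm at most $J^{O(1)}2^{-J}$.
\end{proof}

\end{document}
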